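# Bernstein–Sato polynomials and the log canonical model

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f$ be a nonconstant function on a smooth complex variety $X$ of dimension $n$. Its Bernstein–Sato polynomial $b_{f,x}(s)$ at a point $x$ is the monic polynomial of least degree such that $b_{f,x}(s)f^s\in\mathcal D_X[s]f^{s+1}$ near $x$. To a divisor $E$ over $\{f=0\}$ one attaches two integers, the order $N_E$ of $f$ along $E$ and the log discrepancy $\nu_E$. By Kashiwara [Ka] and Lichtin [Li], each root of $b_{f,x}$ has the form $-(\nu_E+j)/N_E$, with $E$ on a log resolution and $j\geq0$.

The converse question, which of these numbers really are roots, is much less understood. It underlies the strong monodromy conjecture of Igusa and of Denef and Loeser [DL1], [DL2]. The $p$-adic, topological and motivic zeta functions of $f$ have their poles among the numbers $-\nu_E/N_E$, and the conjecture says that every actual pole is a root of $b_{f,x}$.

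For plane curves Loeser [Lo1] proved the conjecture by showing that the rupture divisors give roots. Veys [V] observed that these are the exceptional divisors of the log canonical model. In higher dimension there are results for Newton nondegenerate polynomials under a nonresonance condition [Lo2]. The papers [ELT] and [LPS] treat further nondegenerate cases of the weak conjecture, which concerns only monodromy eigenvalues. For hyperplane arrangements, Budur, Mustaţă and Teitler [BMT] reduced the strong conjecture to their $n/d$ conjecture. Walther [W] proved the latter for tame arrangements, and Davis and Yang [DY] have announced a general proof.

We extend Loeser's theorem to all functions in all dimensions. Let $\pi:(Y^c,D^c)\to X$ be the log canonical model of $X$ with the reduced zero divisor of $f$.

**Theorem A.** *For every component $E$ of $D^c$ and every $x\in\pi(E)$, the number $-\nu_E/N_E$ is a root of $b_{f,x}$. If $k$ components with the same ratio pass through a point over $x$ at which $(Y^c,D^c)$ has simple normal crossings, then this root has multiplicity at least $k$.*

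No assumption is made on the singularities of $f$, on its multiplicities, or on resonance. Section 5 draws the following consequences.

- The strong monodromy conjecture holds whenever the log canonical model has toric singularities. Theorem 5.2.1 gives the precise statement for each zeta function.
- If $f$ is homogeneous of degree $d$ and $\mathbb P^{n-1}\setminus\{f=0\}$ is of log general type, then $-n/d$ is a root. For products of linear forms this is the $n/d$ conjecture.
- The strong monodromy conjecture holds for every Newton nondegenerate polynomial divisible by $x_1\cdots x_n$, and for a larger class described in (5.4).

We do not prove the conjecture in general. Other singularities of $(Y^c,D^c)$ can produce poles which the method does not reach. The pole $-n/2$ of $x_1^2+\dots+x_n^2$, for $n\geq3$, is the simplest example.

Loeser's method is to take the residue of $f^{-\nu_E/N_E}dx$ along $E$ and to prove that its cohomology class is nonzero. For this he uses a theorem of Deligne and Mostow [DM] and its generalization by Esnault and Viehweg [EV1], which rests on a vanishing theorem. The difficulty is resonance. When the residue has integral exponents along the boundary of $E$, a nonzero class on $E$ may be an artifact of the resolution.

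We avoid this by applying vanishing to the whole resolution as well as to $E$. As in [Ka], we map a direct image of a logarithmic de Rham complex to $\mathcal O_X[1/f,s]f^s$. In general this map has a kernel, so the direct image only bounds $b_{f,x}$ from above. We twist the complex by the negative of the moving part of a log pluricanonical system, and show that the kernel is then zero. The functional equation therefore holds in the direct image itself, where we can take its residue.

## 2. Visible strata

**(2.1) Notation.** All our statements are local on $X$. We assume that $X$ is affine with étale coordinates $x_1,\dots,x_n$, and we put $dx=dx_1\wedge\dots\wedge dx_n$ and $U=\{f\neq0\}$.

A *log resolution* is a projective morphism $\mu:Y\to X$ which is an isomorphism over $U$, with $Y$ smooth and $D=Y\setminus U=\sum E_i$ a simple normal crossing (snc) divisor. We write
$$F=\operatorname{div}(\mu^*f)=\sum N_iE_i,\qquad \operatorname{div}(\mu^*dx)=\sum(\nu_i-1)E_i .$$
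For a set $J$ of indices, put $E_J=\bigcap_{i\in J}E_i$ and $E_J^\circ=E_J\setminus\bigcup_{i\notin J}E_i$. A *stratum* is an irreducible component of some $E_J$ with $J\ne\emptyset$.

The log canonical model is a projective birational morphism $\pi:Y^c\to X$ with $Y^c$ normal, such that $(Y^c,D^c)$ is log canonical and $K_{Y^c}+D^c$ is ample over $X$. Here $D^c$ is the sum of the strict transform of $\{f=0\}_{\rm red}$ and all exceptional divisors. It exists by [OX, Theorem 1.1], and it is an isomorphism over $U$.

**(2.2) The main theorem.** A section of $m(K_Y+D)$ is a form $g\,(dx)^{\otimes m}$ with $g\in\mathcal O(U)$ and $\operatorname{ord}_{E_i}g\geq-m\nu_i$ for all $i$. The space of these forms does not depend on the log resolution. Finitely many of them, with coefficients $g_0,\dots,g_r$, define a rational map
$$\varphi=(\mu,[g_0:\dots:g_r]):Y\dashrightarrow X\times\mathbb P^r .$$

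**(2.2.1) Definition.** A stratum $S$ is *visible* if $m\geq1$ and $g_0,\dots,g_r$ can be chosen so that, at the generic point of $S$, one of the forms generates $\mathcal O_Y(m(K_Y+D))$ and $\varphi$ is quasi-finite.

For a divisor $S=E_i$, the second condition just says that $\varphi|_{E_i}$ is generically finite. So visibility of a divisor depends only on the corresponding valuation.

**(2.2.2) Theorem.** *Let $S$ be a visible component of $E_1\cap\dots\cap E_k$, and suppose that $\nu_i/N_i=\alpha$ for $1\le i\le k$. Let $h\in\mathcal O(X)$ vanish on $\mu(E_1),\dots,\mu(E_k)$. If $c(s)\in\mathbb C[s]$ satisfies*
$$c(s)f^s\in\mathcal D_X[s]\,hf^s,$$
*then $(s+\alpha)^k$ divides $c(s)$. In particular, $(s+\alpha)^k$ divides $b_{f,x}$ for all $x\in\mu(S)$.*

For the last assertion take $h=f$ and shrink $X$ around $x$. The proof of the first will be completed in (4.4).

Theorem A follows. Take a log resolution which maps to $Y^c$ and is an isomorphism over the snc locus. Choose $m$ such that $m(K_{Y^c}+D^c)$ is very ample over $X$. Since the pair is log canonical, the sections of this divisor pull back to sections of $m(K_Y+D)$. They show that every stratum meeting the snc locus of $(Y^c,D^c)$ is visible.

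**(2.3) Choice of the resolution.** Until the end of Section 4 we fix $S$, $m$ and $g_0,\dots,g_r$ as in (2.2.1) and (2.2.2). We may add the function $1$ to the $g_j$, so that they have no common zero on $U$. Put
$$D'=D-E_1-\dots-E_k .$$

**(2.3.1) Lemma.** *After replacing $Y$ by a higher log resolution, unchanged near the generic point of $S$, we may assume that $\varphi$ is a morphism and is quasi-finite on $Y\setminus D'$.*

*Proof:* The base ideal of our forms is cosupported in $D$, away from the generic point of $S$. Principalizing it makes $\varphi$ a morphism.

The set $T$ of points which are not isolated in their fiber of $\varphi$ is closed. It lies in $D$ and does not contain $S$, so it contains none of $E_1,\dots,E_k$. Principalize the ideal of $T$ by blowing up centers over $T$. The preimage of $T$ is then a union of components of the new $D'$. $\square$

Now define
$$P=\frac1m\sum_i\max_j\bigl(-\operatorname{ord}_{E_i}g_j\bigr)E_i,\qquad B=\lceil P\rceil=\sum b_iE_i .\tag{2.3.2}$$
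Then $\mathcal O_Y(mP)$ is the pullback of $\mathcal O_{\mathbb P^r}(1)$. We have $P\le\sum\nu_iE_i$, with equality along $E_1,\dots,E_k$. Since the $\nu_i$ are integers,
$$b_i\le\nu_i\ \text{ for all } i,\qquad b_i=\nu_i\ \text{ for } i\le k,\qquad \operatorname{Supp}(B-P)\subset D'.\tag{2.3.3}$$

## 3. Vanishing theorems

**(3.1) The projective case.** We need a variant of the Akizuki–Nakano theorem. The method of proof is that of [EV2].

**(3.1.1) Proposition.** *Let $V$ be smooth and projective of pure dimension $d$, with an snc divisor $\Delta=\sum\Delta_i$. Let $\psi:V\to\mathbb P^e$ be a morphism which is quasi-finite on $V\setminus\Delta$. Let $L$ be a line bundle such that*
$$L^{M}\simeq\psi^*\mathcal O(1)\otimes\mathcal O\bigl(\textstyle\sum c_i\Delta_i\bigr),\qquad M\geq2,\quad 0\le c_i<M .$$
*Then*
$$H^q\bigl(V,\Omega^p_V(\log\Delta)(-\Delta)\otimes L\bigr)=0\quad\text{for } p+q>d .$$

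*Proof:* By Serre duality we must show that $H^q(\Omega^p_V(\log\Delta)\otimes L^{-1})=0$ for $p+q<d$. We use induction on $d$, the case $d=0$ being empty.

Let $H_0\subset\mathbb P^e$ be a general hyperplane and $H=\psi^{-1}(H_0)$. Then $\Delta+H$ is snc, and the hypotheses hold on $H$. In view of the residue sequence
$$0\to\Omega^p_V(\log\Delta)\to\Omega^p_V(\log(\Delta+H))\to\Omega^{p-1}_H(\log\Delta)\to0,$$
it suffices to prove the vanishing with $\Delta+H$ in place of $\Delta$.

The bundle $L^{-1}$ has a logarithmic connection with residues $c_i/M$ along $\Delta_i$ and $1/M$ along $H$. Its Hodge to de Rham spectral sequence degenerates at $E_1$ [EV2, Theorem 3.2]. No residue is a positive integer, so its de Rham complex represents $Rj_*\mathcal L$. Here $j$ is the inclusion of $V^\circ=V\setminus(\Delta\cup H)$ and $\mathcal L$ is the local system of flat sections. Thus it remains to show that $H^i(V^\circ,\mathcal L)=0$ for $i<d$.

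The monodromy of $\mathcal L$ around $H$ is nontrivial, so $Rj_*\mathcal L$ has zero stalks at all points of $H$. As $\psi$ is proper, $G=R\psi_*Rj_*\mathcal L[d]$ has zero stalks on $H_0$. Therefore
$$H^{i}(V^\circ,\mathcal L)=H^{i-d}_c(\mathbb P^e\setminus H_0,\,G).$$
The map $\psi j$ is quasi-finite, so $G$ lies in perverse degrees $\geq0$ [BBD, 2.2.5]. On an affine variety such a complex has no compactly supported cohomology in negative degrees [BBD, 4.1.2]. $\square$

**(3.2) The relative case.** Let $(V,\Delta)$ be either $(Y,D)$, or $(E_J,D'|_{E_J})$ with $\emptyset\neq J\subset\{1,\dots,k\}$. Put $d=\dim V$ and $L=\mathcal O_Y(B)|_V$.

**(3.2.1) Proposition.** *We have $H^q(V,\Omega_V^p(\log\Delta)(-\Delta)\otimes L)=0$ for $p+q>d$.*

*Proof:* Let $\bar X$ be the projective closure of $X$ in some affine embedding. Choose a smooth projective $\bar Y\supset Y$ such that $\varphi$ extends to a morphism $\bar Y\to\bar X\times\mathbb P^r$ and $\bar Y\setminus U$ is snc. Since $\mu$ is proper, the pullback $H_\infty$ of the hyperplane at infinity of $\bar X$ has support $\bar Y\setminus Y$.

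Define $\bar P$ by the formula (2.3.2) on $\bar Y$, and put $L_t=\mathcal O(\lceil\bar P\rceil+tH_\infty)$ for $t\geq1$. Then
$$L_t^{2m}=\mathcal O(2m\bar P+2mtH_\infty)\otimes\mathcal O\bigl(2m(\lceil\bar P\rceil-\bar P)\bigr).$$
The first factor is the pullback of a very ample bundle on $\bar X\times\mathbb P^r$. The divisor in the second has coefficients in $[0,2m)$, and by (2.3.3) it does not involve $E_1,\dots,E_k$.

Let $\bar V$ be the closure of $V$, and let $\bar\Delta$ be the complement of $V\setminus\Delta$ in $\bar V$. By Lemma 2.3.1, Proposition 3.1.1 applies to $(\bar V,\bar\Delta,L_t|_{\bar V})$. The direct limit over $t$ gives the claim. $\square$

**(3.3) Koszul complexes.** Let $\xi_1,\dots,\xi_n$ be the fiber coordinates on $T^*X$. Consider the following complexes, each placed so that its top forms are in degree $0$:
$$K=\Bigl(\Omega_Y^{n+\bullet}(\log D)(-B)[\xi,s],\ \ \bigl(\textstyle\sum\xi_j\,dx_j+s\,df/f\bigr)\wedge\Bigr),$$
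$$K_J=\Bigl(\Omega_{E_J}^{n-|J|+\bullet}(\log D')\otimes\mathcal O_Y(-B)[\xi],\ \ \textstyle\sum\xi_j\,dx_j\wedge\Bigr).$$
Here $J$ is as in (3.2).

**(3.3.1) Proposition.** *We have $\mathbb H^i(Y,K/fK)=0$ and $\mathbb H^i(E_J,K_J)=0$ for $i<0$.*

*Proof:* We first bound the supports. Let $\Lambda\subset T^*X$ be the set of pairs $(\mu(y),\xi)$ such that $y$ lies in some $E_I^\circ$ and $\xi$ vanishes on $d\mu(T_yE_I^\circ)$. By generic smoothness, each $E_I^\circ$ is a finite union of smooth pieces which map submersively onto smooth subvarieties of $X$. The set $\Lambda$ lies in the union of the conormal bundles of these subvarieties. Hence $\dim\Lambda\le n$.

A Koszul complex is exact wherever its defining logarithmic 1-form is nonzero. For $K_J$, the zero locus of the form maps into $\Lambda$. For $K$, the residue of the form along $E_i$ is $N_is$, so the part of its zero locus over $D$ maps into $\Lambda\times\{s=0\}$.

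Let $K'$ and $K'_J$ be the Koszul complexes of the same 1-forms with terms $\Omega_V^{d+\bullet}(\log\Delta)(-\Delta)\otimes L$, in the notation of (3.2). By Proposition 3.2.1, they have no hypercohomology in positive degrees. The same is then true of $K'/fK'$.

Put $R=\mathcal O(X)[\xi]$. The wedge product identifies $\mathcal Hom(K'_J,\omega_{E_J}[\xi])$ with $K_J[-d]$, and similarly for $K$. So Grothendieck duality for $V\to X$ gives
$$R\Gamma(K_J)\simeq R\mathrm{Hom}_R\bigl(R\Gamma(K'_J),R\bigr)[n],$$
and the same formula for $K$ over $R[s]$. Taking the cone of $f$ in the latter, we get
$$R\Gamma(K/fK)\simeq R\mathrm{Hom}_{R[s]}\bigl(R\Gamma(K'/fK'),R[s]\bigr)[n+1].$$

Over a regular ring $A$, a bounded coherent complex $G$ with $H^{>0}(G)=0$ and support of codimension at least $c$ satisfies $\operatorname{Ext}_A^i(G,A)=0$ for $i<c$. By the bounds on supports, we may take $c=n$ in the first formula and $c=n+1$ in the second. $\square$

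## 4. Logarithmic de Rham complexes

**(4.1) Reminder on direct images.** Let $\mathcal D_{Y\to X}=\mathcal O_Y\otimes_{\mu^{-1}\mathcal O_X}\mu^{-1}\mathcal D_X$. It is free over $\mathcal O_Y$ on the monomials $\partial^a$ in the $\partial_j=\partial/\partial x_j$. For an integral divisor $G$ supported on $D$, put
$$C(G)=\Omega_Y^{n+\bullet}(\log D)(-G)\otimes_{\mathcal O_Y}\mathcal D_{Y\to X}[s],$$
with differential
$$\omega\otimes\partial^a\longmapsto\Bigl(d\omega+s\frac{df}f\wedge\omega\Bigr)\otimes\partial^a+\sum_j(dx_j\wedge\omega)\otimes\partial_j\partial^a .\tag{4.1.1}$$
This is a complex of right $\mathcal D_X[s]$-modules. Over $U$ it is the Spencer resolution of $\omega_U[s]f^s$. Restriction to $U$ therefore gives a $\mathcal D_X[s]$-linear map
$$\mathbb H^0(Y,C(G))\longrightarrow\mathcal O(U)[s]\,f^sdx .\tag{4.1.2}$$

We filter $C(G)$ by letting the $l$-th step in degree $-i$ consist of the elements of total degree at most $l-i$ in $\partial$ and $s$. This filtration is exhaustive and vanishes for $l<0$. For $G=B$, the associated graded complex is $K$.

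**(4.2) Injectivity.**

**(4.2.1) Proposition.** *The map (4.1.2) is injective for $G=B$.*

*Proof:* For $t\geq1$, multiplication by $f^t$ identifies the associated graded complex of
$$C(B-tF)\big/C(B-(t-1)F)$$
with $K/fK$. By Proposition 3.3.1, this quotient has $\mathbb H^{-1}=0$. So each map
$$\mathbb H^0\bigl(C(B-(t-1)F)\bigr)\to\mathbb H^0\bigl(C(B-tF)\bigr)$$
is injective. The inclusion $U\subset Y$ is affine, and hypercohomology commutes with direct limits. Hence the limit of these groups is the target of (4.1.2). $\square$

**(4.3) Residues.** Put $\sigma=s+\alpha$ and $\theta=df/f$. Let $\bar C$ be the complex obtained from $C(B)$ by setting $s=-\alpha$, and let $\delta$ be its differential. Thus $C(B)=\bar C[\sigma]$, with differential $\delta+\sigma\theta\wedge$.

The connection $d-\alpha\theta$ on $\mathcal O_Y(-B)$ has residue $b_i-\alpha N_i$ along $E_i$. By (2.3.3) this is zero for $i\le k$, so the connection has poles only along $D'$. Consequently $\delta$ preserves the weight filtration along $E_1+\dots+E_k$, which is induced by
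$$W_l\,\Omega_Y^p(\log D)=\Omega_Y^l(\log D)\wedge\Omega_Y^{p-l}(\log D')\qquad(l\le p),$$
with $W_l$ equal to the whole sheaf for $l\geq p$. We have $W_k\bar C=\bar C$. The Poincaré residue gives
$$\operatorname{gr}^W_l\bar C\simeq\bigoplus_{|J|=l}Q_J,\qquad Q_J=\Omega_{E_J}^{n-l+\bullet}(\log D')\otimes\mathcal O_Y(-B)\otimes\mathcal D_{Y\to X}.$$

**(4.3.1) Lemma.** *For $\emptyset\ne J\subset\{1,\dots,k\}$ we have $\mathbb H^{-1}(Q_J)=0$, and the map*
$$H^0\bigl(E_J,\ \Omega_{E_J}^{n-|J|}(\log D')\otimes\mathcal O_Y(-B)\bigr)\to\mathbb H^0(Q_J),\qquad\omega\mapsto\omega\otimes1,$$
*is injective.*

*Proof:* Filter $Q_J$ by the order in $\partial$, as in (4.1). Up to signs the associated graded complex is $K_J$. So each graded piece has $\mathbb H^{-1}=0$, by Proposition 3.3.1. The same follows for $Q_J$ and for its quotient by the lowest step of the filtration. That step is the sheaf of top forms, placed in degree $0$. $\square$

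We now form a version of Steenbrink's double complex [St]. Since $\theta\wedge W_j\subset W_{j+1}$, the subspace $\bigoplus_{j\geq0}\sigma^jW_j\bar C$ of $C(B)$ is a subcomplex of right $\mathcal D_X[s]$-modules. Let
$$A=\bigoplus_{j=0}^{k-1}\sigma^j\bigl(\bar C/W_j\bar C\bigr)$$
be the quotient. It is annihilated by $\sigma^k$.

By (2.3.3), the form $\mu^*dx$ is a global section of $\Omega^n_Y(\log D)(-B)$. Let $u\in\mathbb H^0(C(B))$ be the class of $\mu^*dx\otimes1$, and let $\bar u$ be its image in $\mathbb H^0(A)$.

**(4.3.2) Proposition.** *We have $\sigma^{k-1}\bar u\neq0$.*

*Proof:* Put $I=\{1,\dots,k\}$. The last summand $A'=\sigma^{k-1}(\bar C/W_{k-1}\bar C)$ is a subcomplex of $A$ isomorphic to $Q_I$. The class $\sigma^{k-1}\bar u$ comes from the class in $\mathbb H^0(Q_I)$ of the residue of $\mu^*dx$.

Near the generic point of $S$, the form $\mu^*dx$ generates $\Omega_Y^n(\log D)(-B)$, by (2.3.3). So its residue is a nonzero section. By Lemma 4.3.1 its class in $\mathbb H^0(A')$ is nonzero.

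Filter $A/A'$ first by powers of $\sigma$ and then by $W$. This is a finite filtration whose graded pieces are sums of complexes $Q_J$ with $J\neq\emptyset$. So $\mathbb H^{-1}(A/A')=0$, again by Lemma 4.3.1. Hence $\mathbb H^0(A')\to\mathbb H^0(A)$ is injective. $\square$

**(4.4) Proof of Theorem 2.2.2.** Passing to adjoint operators, we can write the hypothesis as
$$c(s)\,f^sdx=(hf^sdx)\cdot\Theta,\qquad\Theta\in\mathcal D_X[s].$$
The map (4.1.2) sends $u$ to $f^sdx$. By Proposition 4.2.1 we therefore have
$$c(s)\,u=(uh)\cdot\Theta\quad\text{in }\mathbb H^0(C(B)).$$

The function $\mu^*h$ vanishes on $E_1,\dots,E_k$, so $\mu^*(h\,dx)\otimes1$ lies in $W_0\bar C$. Thus $uh$ maps to zero in $\mathbb H^0(A)$, and $c(s)\bar u=0$. We know that $\sigma^k\bar u=0$ and $\sigma^{k-1}\bar u\ne0$. So the annihilator of $\bar u$ in $\mathbb C[s]$ is generated by $\sigma^k$, and $\sigma^k$ divides $c(s)$. $\square$

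**(4.5) Several functions.** Let $f=f_1\cdots f_l$. The Bernstein–Sato ideal of $(f_1,\dots,f_l)$ consists of the polynomials $b(s_1,\dots,s_l)$ such that
$$b\prod f_j^{s_j}\in\mathcal D_X[s_1,\dots,s_l]\prod f_j^{s_j+1}.$$

**(4.5.1) Corollary.** *For every visible divisor $E$, each element $b$ of this ideal vanishes on the hyperplane $\nu_E+\sum_j s_j\operatorname{ord}_Ef_j=0$.*

*Proof:* Let $a_1,\dots,a_l$ be positive integers and $g=\prod f_j^{a_j}$. Visibility depends only on $U$, so $E$ is visible for $g$. Substitute $s_j=a_js$ and apply Theorem 2.2.2 to $g$, with $h=f$. We find that $b$ vanishes where the line through $(a_1,\dots,a_l)$ meets the hyperplane. These points are Zariski dense in the hyperplane. $\square$

## 5. Poles of zeta functions

**(5.1) Reminder on zeta functions.** Let $f(x)=0$. The local topological and naive motivic zeta functions are
$$Z^{\rm top}_{f,x}(s)=\sum_J\chi\bigl(E_J^\circ\cap\mu^{-1}(x)\bigr)\prod_{i\in J}\frac1{\nu_i+N_is},$$
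$$Z_{f,x}(T)=\mathbb L^{-n}\sum_J\bigl[E_J^\circ\cap\mu^{-1}(x)\bigr]\prod_{i\in J}\frac{(\mathbb L-1)\mathbb L^{-\nu_i}T^{N_i}}{1-\mathbb L^{-\nu_i}T^{N_i}}.$$
The second has coefficients in $\mathcal M=K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$. Both are independent of the resolution [DL1], [DL2]. More generally, by the change of variables formula, the contribution of any constructible subset of $Y$ is unchanged when we pass to a higher resolution or add snc components with $(N,\nu)=(0,1)$.

The strong monodromy conjecture for $Z^{\rm top}_{f,x}$ says that its poles are roots of $b_{f,x}$. For $Z_{f,x}$ it says that this series lies in the ring obtained from $\mathcal M[T]$ by inverting the elements $1-\mathbb L^{-\nu}T^N$ with $b_{f,x}(-\nu/N)=0$.

**(5.2) Models with toric singularities.** Let $\pi':Y'\to X$ be projective and an isomorphism over $U$, with $Y'$ normal. Call this model *locally toric* if, étale locally, $Y'$ is a toric variety and $Y'\setminus U$ is a union of some of its toric divisors. Abelian quotients of snc pairs are examples.

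A more restrictive condition is that $U\subset Y'$ be a toroidal embedding without self-intersection [KKMS]. In that case $Y'\setminus U$ is locally the whole toric boundary.

**(5.2.1) Theorem.** *Suppose that every component of $Y'\setminus U$ is visible. This holds, for instance, if $Y'=Y^c$.*

*(a) If $Y'$ is locally toric, then the strong monodromy conjecture holds for $Z^{\rm top}_{f,x}$.*

*(b) If $U\subset Y'$ is a toroidal embedding without self-intersection, then it also holds for $Z_{f,x}$.*

*(c) If $(Y^c,D^c)$ is snc, then $b_{f,x}(s)Z^{\rm top}_{f,x}(s)$ is a polynomial.*

*Proof:* (a) Take a log resolution dominating $Y'$. For $y\in\pi'^{-1}(x)$, let $Z_y$ be the contribution of its fiber over $y$. Then $Z^{\rm top}_{f,x}$ is the integral of the constructible function $y\mapsto Z_y$ with respect to the Euler characteristic. So it suffices to find the poles of each $Z_y$.

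Étale locally, $y$ is the fixed point of the toric variety of an $n$-dimensional cone $\gamma$. The divisors of $f$ and of $dx$ are supported on the toric boundary. Hence, up to units, $f$ is a monomial and $dx$ is a monomial times the invariant volume form. So $N$ and $\nu$ are linear functions on $\gamma$. Computing with a smooth subdivision of $\gamma$, we obtain
$$Z_y=\int_\gamma e^{-\nu(v)-sN(v)}\,dv\qquad(s>0).$$

Now triangulate $\gamma$ using only its own rays. This shows that the poles of $Z_y$ are among the numbers $-\nu/N$ of the rays with $N>0$. These rays correspond to components of $Y'\setminus U$ through $y$, and Theorem 2.2.2 applies to them.

(b) Let $O_\gamma$ be the locally closed stratum of $Y'$ attached to a cone $\gamma$ of its cone complex. As before, $N$ and $\nu$ are linear on $\gamma$. A smooth projective subdivision of the complex gives a log resolution. Its strata over $O_\gamma$ are Zariski locally trivial torus bundles, so
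$$Z_{f,x}(T)=\mathbb L^{-n}\sum_\gamma\bigl[O_\gamma\cap\pi'^{-1}(x)\bigr](\mathbb L-1)^{\dim\gamma}\sum_{v}\mathbb L^{-\nu(v)}T^{N(v)} .$$
Here $v$ runs over the lattice points in the relative interior of $\gamma$. Triangulating as in (a), we see that the inner sum needs only the denominators $1-\mathbb L^{-\nu}T^N$ attached to the rays of $\gamma$. We conclude by Theorem 2.2.2.

(c) Compute $Z^{\rm top}_{f,x}$ on $Y^c$. A pole of order $k$ at $-\alpha$ requires $k$ components with ratio $\alpha$ through a point over $x$. Theorem A gives the claim. $\square$

**(5.2.2) Example.** Every $f$ divides a function to which (c) applies. Let $Y$ be a log resolution obtained by smooth blowups, and let $G$ be an effective exceptional divisor with $-G$ ample over $X$. For $l\gg0$, a general section $h$ of $\mathcal O_Y(-lG)$ is a function on $X$ with divisor $lG+H$. The divisor $D+H$ is snc, and $K_Y+D+H$ is ample over $X$. So $(Y,D+H)$ is the log canonical model for $f^ah^b$, for all $a,b\geq1$.

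**(5.3) Homogeneous polynomials.**

**(5.3.1) Corollary.** *Let $f\in\mathbb C[x_1,\dots,x_n]$ be homogeneous of degree $d$, not necessarily reduced. If $\mathbb P^{n-1}\setminus\{f=0\}$ is of log general type, then $-n/d$ is a root of $b_{f,0}$.*

*Proof:* Let $(E,\Delta)\to\mathbb P^{n-1}$ be a log resolution of the projective hypersurface. Let $q:Y\to E$ be the total space of the pullback of $\mathcal O(-1)$. Then $Y\to\mathbb A^n$ is a log resolution of $f$, with $D=E+q^*\Delta$ and $K_Y+D\sim q^*(K_E+\Delta)$.

By assumption $K_E+\Delta$ is big. The pullbacks of the sections of a high multiple show that the zero section $E$ is visible. It has $N_E=d$ and $\nu_E=n$. $\square$

**(5.3.2) Example.** Let $f$ define a central, essential, indecomposable hyperplane arrangement, with any multiplicities. The projective complement is a closed subvariety of a torus. Its Euler characteristic is, up to sign, Crapo's beta invariant, which is nonzero [C]. So it is not stable under any subtorus of positive dimension, and it is therefore of log general type [I]. Thus Corollary 5.3.1 contains the $n/d$ conjecture of [BMT].

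**(5.4) Newton polyhedra.** Let $f\in\mathbb C[x_1,\dots,x_n]$ vanish at $0$, and let $\Gamma\subset\mathbb R^n_{\geq0}$ be its Newton polyhedron. We assume that $f$ is nondegenerate: for each compact face of $\Gamma$, the corresponding part of $f$ defines a smooth hypersurface in the torus.

Write a facet $\tau$ of $\Gamma$ as $\langle v,\cdot\rangle=N_\tau$, with $v\in\mathbb Z^n_{\geq0}$ primitive, and put $\nu_\tau=v_1+\dots+v_n$. Call $\tau$ *deep* if $\tau\cap[1,\infty)^n$ has dimension $n-1$.

**(5.4.1) Theorem.** *(a) For every deep facet $\tau$, the number $-\nu_\tau/N_\tau$ is a root of $b_{f,0}$.*

*(b) If all facets with $N_\tau>0$ are deep, then the strong monodromy conjecture holds for $Z_{f,0}$ and $Z^{\rm top}_{f,0}$. This is the case whenever $x_1\cdots x_n$ divides $f$.*

*Proof:* (a) Take the toric modification given by a smooth subdivision of the normal fan of $\Gamma$. By nondegeneracy, the total transform of $\{x_1\cdots x_nf=0\}$ is snc over a neighborhood $X$ of $0$. For a lattice point $a\in m\Gamma$, the form
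$$\omega_a=\frac{x^a}{f^m}\Bigl(\frac{dx}{x_1\cdots x_n}\Bigr)^{\otimes m}$$
is logarithmic on this model. Hence it has a pole of order at most $m$ along every divisor over $X$.

If all $a_i\geq m$, then $\omega_a$ is also regular on $U$. It is then a section of $m(K_Y+D)$ for any log resolution $Y$ of $f$.

Choose $Y$ so that it contains the toric divisor $E$ with weight vector $v$. This divisor has $N_E=N_\tau$ and $\nu_E=\nu_\tau$, and its center contains $0$. For $a\in m\tau$, the form $\omega_a$ has a pole of order exactly $m$ along $E$.

For suitable $m$, the differences $a-a'$ of lattice points of $m(\tau\cap[1,\infty)^n)$ span the hyperplane $v^\perp$. So finitely many ratios $\omega_a/\omega_{a'}=x^{a-a'}$ define a generically finite map on $E$. Thus $E$ is visible, and Theorem 2.2.2 applies.

(b) For nondegenerate $f$, the poles of both zeta functions lie among $-1$ and the numbers $-\nu_\tau/N_\tau$ with $N_\tau>0$; see [DL1] and [BV]. The number $-1$ is always a root of $b_{f,0}$, and the others are roots by (a). If $x_1\cdots x_n$ divides $f$, then $\Gamma\subset[1,\infty)^n$, so every facet is deep. $\square$
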